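# Accessibility implies the Bernoulli property in center dimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every accessible, volume-preserving $C^2$ partially hyperbolic diffeomorphism with one-dimensional center is isomorphic to a Bernoulli shift. No assumption is made on the center Lyapunov exponent, on dynamical coherence, or on the rate of mixing. Combined with known accessibility theorems, this strengthens the conclusions of the Hertz–Hertz–Ures conjecture, and of the Pugh–Shub conjecture in center dimension one, from ergodicity to the Bernoulli property.

## 1. Introduction

Let $M$ be a closed connected manifold with a smooth positive probability measure $m$. A diffeomorphism $f$ is *partially hyperbolic* if there are an invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles and a metric such that, for unit vectors $v^*\in E^*_x$,
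$$\|Df v^s\|<\|Df v^c\|<\|Df v^u\|,\qquad \|Dfv^s\|<1<\|Dfv^u\|.$$
It is *accessible* if any two points are joined by finitely many arcs in leaves of the stable and unstable foliations $W^s,W^u$. It is *Bernoulli* if $(f,m)$ is measurably isomorphic to a Bernoulli shift.

**Theorem A.** *Let $f$ be a $C^2$ partially hyperbolic diffeomorphism preserving $m$, with $\dim E^c=1$. If $f$ is accessible, then $f$ is Bernoulli.*

Dolgopyat, Kanigowski and Rodriguez Hertz [DKR] asked whether every accessible volume-preserving partially hyperbolic system is Bernoulli. Theorem A answers this for one-dimensional center, in every ambient dimension.

**Corollary B.** *A $C^2$ volume-preserving partially hyperbolic diffeomorphism of a closed 3-manifold is Bernoulli, unless an immersed 2-torus is tangent to $E^s\oplus E^u$. If $\pi_1(M)$ is not virtually solvable, it is always Bernoulli.*

*Proof.* If $\pi_1(M)$ is not virtually solvable, $f$ is accessible by Corollary 1.1 of the preprint [FP]. Otherwise, lift $f$ to a finite cover with solvable fundamental group. By [HS, Corollary 1.5], the lift is accessible, or is Anosov, or has a torus tangent to $E^s\oplus E^u$. The first two properties descend to $f$, and volume-preserving $C^2$ Anosov diffeomorphisms are Bernoulli. ∎

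**Corollary C.** *For $2\le r\le\infty$, the Bernoulli property holds on a $C^1$-open and $C^r$-dense subset of the volume-preserving $C^r$ partially hyperbolic diffeomorphisms with one-dimensional center.*

*Proof.* Accessibility holds on such a set [HHU1]. ∎

### Previous results

Under the hypotheses of Theorem A, $f$ is known to have the K-property [BW, HHU1]. Hertz, Hertz and Ures [HHU2] conjectured that in dimension three a torus tangent to $E^s\oplus E^u$ is the only obstruction to ergodicity. Feng and Ures [FU1] proved this in the homotopy class of the identity, and Fenley and Potrie [FP] completed the general case; see also [FU2]. These results give the K-property. That property does not imply the Bernoulli property for smooth systems, even in dimension four [KRV].

If the center exponent is nonzero, Theorem A follows from Pesin's theory [Pe]. This led to a $C^1$-dense version of Corollary C [BMVW].

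What is new is the case of zero center exponent. There the Bernoulli property was known only with additional structure:

- for mixing Anosov flows [Ra] and weakly mixing isometric extensions of Bernoulli systems [Ru];
- under absolute continuity hypotheses on foliations involving the center [PTV, Po];
- under exponential mixing [DKR], which holds near time-one maps of generic volume-preserving three-dimensional Anosov flows [TZ].

### Outline

Following Ornstein and Weiss [OW], we match the futures of different unstable discs. Let $\varphi=\log\|Df|_{E^c}\|$. There are two cases.

If $\varphi$ is not a coboundary, we show that discs at a fixed small distance stay together for an infinite expected time. The time needed to bring them close is then negligible (§§3–5).

If $\varphi$ is a coboundary, discs at distance $\delta$ can be matched for time about $1/\delta$. We prove equidistribution at scale $\delta$ in time $\delta^{-\gamma}$ with $\gamma<1$ (§§6–7). The center flow need not preserve volume in this case.

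## 2. Preliminaries

Let $f$ satisfy the hypotheses of Theorem A. It has the K-property [BW]. If $m(\varphi)\ne0$, all Lyapunov exponents are nonzero and $f$ is Bernoulli [Pe]. **We assume from now on that $m(\varphi)=0$.** The hypotheses are symmetric under $f\leftrightarrow f^{-1}$.

Call $\varphi$ a *coboundary* if $\varphi=g\circ f-g$ with $g$ Hölder. By Wilkinson [Wi, Theorem A, II–III], it suffices that this equation hold almost everywhere with $g$ measurable.

Write $u=\dim E^u$, $s=\dim E^s$ and $D=u+s+1$. Positive constants $C,c$ may change from line to line, and $\asymp$ means equality up to bounded factors. Let $W^u_r(x)=W^u_{loc}(x)\cap B(x,r)$, and fix a small $r_0$. Let $J^u_n,J^s_n$ be the Jacobians of $f^n$ along $E^u,E^s$.

### 2.1. Standard facts

There are $\alpha,\lambda\in(0,1)$ such that the following hold [BP, PSW, BBI].

**(F1)** The invariant bundles, and the local stable and unstable leaves, depend $\alpha$-Hölder continuously on the point. The maps $f|_{W^s}$ and $f^{-1}|_{W^u}$ contract by $\lambda$. Both foliations are absolutely continuous with bounded local Jacobians. The logarithms of the conditional densities of $m$ on local leaves are uniformly $\alpha$-Hölder.

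**(F2)** The union of the local stable leaves through a short curve tangent to $E^c$ is a $C^1$ disc tangent to $E^s\oplus E^c$. Hence nearby points $x,y$ are joined by a center arc, a stable arc and an unstable arc, of total length at most $Cd(x,y)$. The center arc can be taken in any prescribed center curve through $x$.

**(F3)** Suppose $d_j=d(f^jz,f^jz')$ is small for $0\le j\le n$. Let $\theta_j$ be the angle between $E^u(f^jz)$ and $E^u(f^jz')$. Since $f$ is $C^2$ and the unstable cone is contracted, $\theta_j\le C\lambda^jd_0^\alpha+C\sum_{i\le j}\lambda^{j-i}d_i$. Therefore
$$\theta_n+|\log J^u_n(z)-\log J^u_n(z')|\le C\Big(d_0^\alpha+\sum_{j\le n}d_j\Big).$$

Put
$$S_n=\log\|Df^n|_{E^c}\|,\quad a_n=e^{\alpha S_n}\quad(n\in\mathbb Z),\qquad V_n=\sum_{j=0}^na_j,\qquad \Gamma=e^{\alpha\|\varphi\|_\infty}.$$
Volume preservation gives $J^u_nJ^s_ne^{S_n}\asymp1$.

### 2.2. Regular measures

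Define the unstable averages
$$A_rH(x)=\frac{\int_{W^u_r(x)}H(z)\,(r-d(x,z))\,dz}{\int_{W^u_r(x)}(r-d(x,z))\,dz},$$
and the stable averages $A^s_r$ likewise. A probability measure $\mu=\rho m$ is *$R$-regular* if $|\log\rho(x)-\log\rho(y)|\le R\,d^u(x,y)^\alpha$ whenever $y\in W^u(x)$. Here $d^u$ is the leaf distance.

The kernel of $A_r$ is symmetric up to a factor $e^{O(r^\alpha)}$. By (F1), every $R$-regular $\mu$ therefore satisfies
$$\mu(A_rH)=e^{O_R(r^\alpha)}\mu(H)\qquad(H\ge0).\tag{2.1}$$
In particular $A_r$ is bounded on $L^2(m)$.

Take a finite partition of $M$ with small diameter and piecewise smooth boundaries. Let $\mathcal P_0$ be its refinement into local unstable leaves, and put $\mathcal P=\bigvee_{j\ge0}f^j\mathcal P_0$. Let $E_t$ be conditional expectation with respect to $f^t\mathcal P$. These partitions become coarser as $t$ increases, and $(E_th)\circ f^j=E_{t-j}(h\circ f^j)$. For $L\ge0$:

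- atoms of $f^{-L}\mathcal P$ have diameter at most $C\lambda^L$;
- $W^u_{r_0}(x)\subset(f^L\mathcal P)(x)$ for $x$ outside a set of measure $C\lambda^L$.

Indeed, the inclusion can fail only if some $f^{-j}x$ with $j\ge L$ is $C\lambda^j$-close to the boundary of the finite partition.

It follows that $\lim_{t\to\infty}E_th$ is essentially constant on unstable leaves. These are the Pesin unstable manifolds, so the limit is measurable with respect to the Pinsker algebra [LY, Theorem B]. By the K-property, $E_th\to m(h)$ in $L^2$.

**Lemma 2.1.** *Let $\mu_i$ be $R$-regular, with weights $\pi_i\ge0$ such that $\sum\pi_i\mu_i\le m$. For bounded $h\ge0$,*
$$\sum_i\pi_i\,|\mu_i(h\circ f^{T+L})-m(h)|\le\|E_Th-m(h)\|_1+C_R\lambda^{\alpha L}m(h).$$

*Proof.* Let $H=h\circ f^{T+L}$. The density $\rho_i$ of $\mu_i$ satisfies $|\rho_i-E_{-L}\rho_i|\le C_R\lambda^{\alpha L}\rho_i$. Hence $|\mu_i(H)-\mu_i(E_{-L}H)|\le C_R\lambda^{\alpha L}\mu_i(H)$. Now use $E_{-L}H=(E_Th)\circ f^{T+L}$ and sum over $i$. ∎

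### 2.3. Matching nearby unstable discs

Fix a small $c_0>0$. Call $(z,n,\delta)$ *admissible* if $\delta^\alpha V_n(z)\le c_0$. If $\varphi$ is a coboundary, call it admissible as soon as $\delta\le c_0$.

**Lemma 2.2.** *Let $G\subset W^u_{2r_0}(x)$ consist of points $z$ within distance $\delta$ of $W^u_{3r_0}(y)$ such that $(z,n,\delta)$ is admissible. There is an injection $\psi:G\to W^u_{loc}(y)$, locally the restriction of a $C^1$ diffeomorphism, with*
$$d(f^jz,f^j\psi z)\le C\delta e^{S_j(z)}\ \ (0\le j\le n),\qquad|\log\operatorname{Jac}\psi(z)|\le C\Big(\delta^\alpha+\delta\sum_{j\le n}e^{S_j(z)}\Big).$$

*Proof.* Join $z$ to a point $z'\in W^u_{loc}(y)$ by a center arc and a stable arc, of total length $\ell_0\le C\delta$. Let $\ell_j$ be the length of the $j$-th image of this path. By domination,
$$\ell_{j+1}\le\ell_j\exp\big(\varphi(f^jz)+C\ell_j^\alpha\big).$$
If $\delta^\alpha V_n(z)\le c_0$, induction gives $\ell_j\le2\ell_0e^{S_j(z)}$. If $\varphi$ is a coboundary, then $\ell_j\le C\ell_0$ directly.

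Fix a smooth distribution $N$ complementary to $E^u$. Let $f^n\psi z$ be the intersection of $W^u_{loc}(f^nz')$ with the small disc $\exp(N_{f^nz})$. It is joined to $f^nz'$ by an unstable arc of length at most $C\delta e^{S_n(z)}$. Applying the same induction backwards to this arc gives the distance bound.

Two points of a local unstable leaf whose orbits stay close up to time $n$ have their $n$-th iterates in one local unstable leaf. Hence $\psi z$ does not depend on $z'$. For the same reason, if $\psi z_1=\psi z_2$, then $f^nz_1$ and $f^nz_2$ lie in one local leaf and their transverse discs meet. So $z_1=z_2$.

Locally, $f^n\psi f^{-n}$ is the inverse of the tubular projection from one leaf to the other. Its Jacobian is $1+O(d_n+\theta_n)$, and (F3) finishes the proof. ∎

We record a consequence. Let $\varepsilon$ be small, $r^\alpha\le\varepsilon$ and $d(x,y)\le\varepsilon r$. Since $E^u$ is Hölder, $W^u_r(x)$ lies within $C\varepsilon r\le r$ of $W^u_{3r_0}(y)$. Suppose that $(z,n,r)$ is admissible for all $z\in G$. If $H,H'\ge0$ and $H\le(H'\circ\psi)\operatorname{Jac}\psi$ on $G\cap W^u_r(x)$, a change of variables gives
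$$A_r(H1_G)(x)\le(1+C\varepsilon)A_{r'}H'(y),\qquad r'=(1+C\varepsilon)r.\tag{2.2}$$

### 2.4. Noisy observations

Let $(\kappa_a)$ be a finite family of smooth, strictly positive functions with sum $1$. Draw $x$ according to $m$. Given $x$, draw independent symbols $Y_j$, $j\in\mathbb Z$, with $\mathbb P(Y_j=a\mid x)=\kappa_a(f^jx)$. For a word $w$ put $\kappa_w=\prod_{0\le j<|w|}\kappa_{w_j}\circ f^j$.

We will prove that every such process is *very weak Bernoulli*:

> **(VWB)** For every $\varepsilon>0$ there is $n$ such that, for every $\ell$, the conditional law of $Y_{[0,n)}$ given $Y_{[-\ell,0)}$ can be coupled with its unconditional law with at most $\varepsilon n$ expected disagreements, on average over $Y_{[-\ell,0)}$.

This implies Theorem A by Ornstein's theory [Or, Sh]. Very weak Bernoulli processes are Bernoulli, and they form a $\bar d$-closed class. The process of a finite generating partition of $(f,m)$ is a $\bar d$-limit of processes $Y$: approximate the indicators of its atoms in $L^1$ by the $\kappa_a$.

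We fix $(\kappa_a)$ from now on.

## 3. Conformal measures

**Proposition 3.1.** *Let $\nu$ be a probability measure with $\nu(fX)=\int_Xe^{\alpha\varphi}d\nu$ for all Borel $X$. Suppose that*
$$\nu(A_rH)\asymp\nu(H)\asymp\nu(A^s_rH)\tag{3.1}$$
*uniformly in $H\ge0$ and $r\le r_0$. Then $\varphi$ is a coboundary.*

*Proof.* We show that $\nu\ll m$. The choice of scales is inspired by the juliennes of [BW]. Put $\Theta(x,\delta)=\delta^{-D}\nu(B(x,\delta))$.

*Step 1.* We claim that if $\delta^\alpha V_n(x)$ is small enough and $\rho=\delta e^{S_n(x)}$, then
$$\Theta(x,\delta)\le C\,a_n(x)^{-1}\,\Theta(f^nx,C\rho).\tag{3.2}$$
For a large constant $C_1$, let
$$X=\{z:\ d(f^jz,f^jx)\le C_1\delta e^{S_j(x)}\text{ for }0\le j\le n\}.$$
On $X$ the functions $a_n,J^u_n,J^s_n$ are constant up to bounded factors.

Let $y\in B(x,\delta)$. By the proof of Lemma 2.2, $X\cap W^u_{loc}(y)$ contains the $f^n$-preimage of an unstable disc of radius $\rho$. So $A_{C\delta}1_X(y)\ge c(\rho/\delta)^u/J^u_n(x)$, and (3.1) gives
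$$\nu(X)\ge c\,\nu(B(x,\delta))\,(\rho/\delta)^u/J^u_n(x).$$

On the other hand, the intersection of $f^nX$ with a local stable leaf is contained in the $f^n$-image of a stable disc of radius $C\delta$. So it has volume at most $C\delta^sJ^s_n(x)$. Applying (3.1) to $A^s_\rho$ gives
$$\nu(f^nX)\le C\,\nu(B(f^nx,C\rho))\,(\delta/\rho)^sJ^s_n(x).$$
Since $\nu(f^nX)\asymp a_n(x)\nu(X)$ and $J^u_n(x)J^s_n(x)\asymp\delta/\rho$, we obtain (3.2).

*Step 2.* Fix a small $\varepsilon_0$, and let $y\in W^s_{\varepsilon_0}(x)$ and $\delta<\varepsilon_0$. By domination there is a first $n$ with
$$\varepsilon_0\prod_{j<n}\|Df|_{E^s(f^jx)}\|\le\delta e^{S_n(x)}=\rho.$$
Then $\delta e^{S_j(x)}\le C\varepsilon_0\lambda^j$ for $j\le n$, so $\delta^\alpha V_n(x)\le C\varepsilon_0^\alpha$. Also $d(f^nx,f^ny)\le C\rho$ and $|S_j(x)-S_j(y)|\le C$.

Apply (3.2) to $f$ at $x$, and then to $f^{-1}$ at $f^ny$. The factors $a_n$ cancel up to a constant, and
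$$\Theta(x,\delta)\le C\,\Theta(y,C\delta).$$
The same holds along unstable leaves.

*Step 3.* The set $\{x:\limsup_{\delta\to0}\Theta(x,\delta)<\infty\}$ has full volume by Lebesgue differentiation. By Step 2 it is a union of stable leaves and of unstable leaves. By accessibility it is all of $M$, so $\nu\ll m$.

The density $q$ of $\nu$ satisfies $q\circ f=e^{\alpha\varphi}q$, and it is positive almost everywhere by ergodicity. Hence $\alpha\varphi=\log q\circ f-\log q$. ∎

## 4. Peaks of the center derivative

**In §§4–5 we assume that $\varphi$ is not a coboundary.**

Let $\mathcal D(K,R)$ be the set of $x$ for which there is $n\ge0$ with
$$\max_{0\le j\le n}a_{-j}(x)\le R\quad\text{and}\quad\sum_{j=0}^na_{-j}(x)\ge K.$$

**Lemma 4.1.** *For each $R\ge1$ there are $C,c>0$ such that $m(\mathcal D(K,R))\le Ce^{-cK}$ for all $K$.*

*Proof.* By symmetry we may replace $a_{-j}$ by $a_j$ in the definition of $\mathcal D$.

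*Step 1: separation.* Choose $R_0$ bounding, for all $n\ge0$, the $\alpha$-Hölder constants of $\log a_n\circ f^{-n}$ along unstable leaves and of $\log a_{-n}\circ f^n$ along stable leaves. Let $\mathcal U$ be the weak closure of the set of $(R_0+1)$-regular measures, and let $\mathcal S$ be its stable analogue. Both sets are compact and convex.

By (2.1), measures in $\mathcal U\cap\mathcal S$ satisfy (3.1). Put $\mathcal Lg=e^{\alpha\varphi}\,g\circ f-g$. By Proposition 3.1, the compact convex set
$$\{(\mu-\mu',\mathcal L^*\mu):\mu\in\mathcal U,\ \mu'\in\mathcal S\}$$
does not contain $(0,0)$. By Hahn–Banach and approximation, there are smooth $g_1,g$ with
$$\mu(g_1)-\mu'(g_1)+\mu(\mathcal Lg)\le-1\qquad(\mu\in\mathcal U,\ \mu'\in\mathcal S).$$
Let $g^s=\min_{\mu'\in\mathcal S}\mu'(g_1)-g_1$ and $g^u=1+\mathcal Lg-g^s$. These functions are $\alpha$-Hölder. We have $\mu(g^u)\le0$ on $\mathcal U$ and $\mu'(g^s)\le0$ on $\mathcal S$. By telescoping,
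$$\sum_{j<n}a_j\,(g^u+g^s)\circ f^j=\sum_{j<n}a_j+a_n\,g\circ f^n-g.\tag{4.1}$$

*Step 2: a maximal inequality.* For $t>0$ and small $\theta>0$, let
$$Z_n(x,t)=\prod_{j=0}^{n-1}\Big(1+\theta\min\{1,ta_j(x)\}\,g^u(f^jx)\Big),\qquad Z^*_n=\max_{k\le n}Z_k.$$
As a function of $f^nx$, the logarithm of the $j$-th factor has unstable Hölder constant at most $C\theta\lambda^{\alpha(n-j)}$. Fix $\theta$ small, independently of $n$ and $t$. Then $\min\{1,ta_n\}Z_n/\sqrt{Z_n^*}$, as a function of $f^nx$, is a multiple of an $(R_0+1)$-regular density. Therefore
$$\int\frac{Z_{n+1}-Z_n}{\sqrt{Z_n^*}}\,dm\le0.$$

As in pathwise proofs of Doob's inequality, put $\Psi_n=\sqrt{Z_n^*}+Z_n/\sqrt{Z_n^*}$. The arithmetic–geometric mean inequality gives $\Psi_{n+1}-\Psi_n\le(Z_{n+1}-Z_n)/\sqrt{Z_n^*}$. So $m(\Psi_n)\le2$, and
$$m\{x:\sup_nZ_n(x,t)\ge z\}\le2z^{-1/2}.\tag{4.2}$$
By the same argument with $\mathcal S$, this bound also holds for
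$$Z^-_n(x,t)=\prod_{j=1}^n\Big(1+\theta\min\{1,ta_{-j}(x)\}\,g^s(f^{-j}x)\Big).$$

*Step 3: combining the two time directions.* The map $\hat f(x,t)=(fx,ta_1(x))$ preserves $m\times dt/t$. It is conservative by Atkinson's theorem [At], because $m$ is ergodic and $m(\varphi)=0$. Let $t_*=1/(2R\Gamma)$. The first return map of $\hat f$ to $\mathcal B=M\times[t_*,1]$ preserves the restricted measure.

Let $x\in\mathcal D(K,R)$ and $t\in[t_*,2t_*]$. Let $n$ be minimal with $V_n(x)\ge K$, and let $n'>n$ be the next time at which the orbit of $(x,t)$ is in $\mathcal B$. Since $\mathcal B$ is too wide to be jumped over, $ta_j(x)\le1$ for all $j\le n'$. Each visit to $\mathcal B$ has $a_j\ge1/2$, so $n'$ is among the first $2K+2$ return times.

By (4.1), for $\theta$ small,
$$\log Z_{n'}(x,t)+\log Z^-_{n'}(\hat f^{n'}(x,t))\ge(\theta-C\theta^2)\sum_{j<n'}ta_j(x)-C\ge cK-C.$$
One of the two terms on the left is at least half of the right side. By (4.2) and invariance under the return map, such pairs $(x,t)$ have measure at most $C(K+1)e^{-cK/4}$. ∎

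Define
$$\Lambda_N=\sum_{n=0}^Nm(1/V_n),\qquad p=2+D/\alpha.$$

**Lemma 4.2.** *Let $K\ge1$ and $r=cK^{-1/\alpha}$, with $c$ small. For all $x$ and $N$,*
$$\sum_{n\le N}A_r1_{\{V_n\le K\}}(x)\le CK^{p-1}\Lambda_N.$$

*Proof.* Use (2.2) with a fixed small $\varepsilon$. On $\{V_n\le K\}$, the Jacobian of $\psi$ is $\asymp1$ and $V_n\circ\psi\le CK$. Thus
$$A_r1_{\{V_n\le K\}}(x)\le CA_{r'}1_{\{V_n\le CK\}}(y)\qquad\text{for }y\in B(x,\varepsilon r).$$
Integrate over $y$ and use (2.1). The left side is at most $Cr^{-D}m\{V_n\le CK\}\le Cr^{-D}K\,m(1/V_n)$. ∎

**Proposition 4.3.** *We have $\Lambda_N\to\infty$. There are $K_0,c>0$ such that, for all large $N$,*
$$\sum_{n\le N}m\{V_n\le K_0\}\ge c\Lambda_N.$$

*Proof.* Let $\bar V_n=\sum_{j=0}^na_{-j}$. Then $V_n(f^{-n}y)=\bar V_n(y)/a_{-n}(y)$ and $\bar V_n\le(1+\Gamma)\bar V_{n-1}$. Therefore
$$\Lambda_N=\int\sum_{n\le N}\frac{a_{-n}}{\bar V_n}\,dm\asymp1+\int\log\bar V_N\,dm.$$
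By Jensen's inequality and $m(\varphi)=0$, the last integral is at least $\log(N+1)$.

Let $B=2(1+\Gamma)$, and fix $k_0\ge2$ and $y\in M$. For each $i\ge0$ with $B^{i+1}\le\bar V_N(y)$, let
$$I_i=\{n:B^i\le\bar V_n(y)<B^{i+1}\}.$$
These are disjoint intervals in $[0,N]$, and $\sum_{n\in I_i}a_{-n}(y)\ge B^i$. We claim that each $I_i$ contains an $n$ for which one of the following holds:

1. $V_n(f^{-n}y)\le4^{k_0}B$;
2. for some $k\ge k_0$, we have $V_n(f^{-n}y)\le4^{k+1}B$ and $f^{-n}y\in\mathcal D(2^k,4)$.

If some $n\in I_i$ has $a_{-n}\ge4^{-k_0}B^i$, then (1) holds. Otherwise split $I_i$ into the intervals $I_{i,k}$, $k\ge k_0$, on which the running maximum of $a_{-n}$ within $I_i$ lies in $[4^{-k-1}B^i,4^{-k}B^i)$. For some $k$ we have $\sum_{I_{i,k}}a_{-n}\ge2^{-k}B^i$. The first element of this $I_{i,k}$ realizes the running maximum, so it satisfies (2). This proves the claim.

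Integrating over $y$ gives
$$c\Lambda_N-C\le\sum_{n\le N}m\{V_n\le4^{k_0}B\}+\sum_{k\ge k_0}\sum_{n\le N}m\big(\{V_n\le4^{k+1}B\}\cap\mathcal D(2^k,4)\big).$$
The functions $a_{-j}$, $j\ge0$, change by uniformly bounded factors along local unstable leaves. So $A_r1_{\mathcal D(2^k,4)}$ vanishes outside $\mathcal D(2^k/C,4C)$. By (2.1) and Lemmas 4.1 and 4.2, the double sum is at most
$$C\Lambda_N\sum_{k\ge k_0}4^{kp}e^{-c2^k}.$$
This is less than $c\Lambda_N/2$ when $k_0$ is large. ∎

## 5. Proof of (VWB) when $\varphi$ is not a coboundary

Fix $N$. An *attempt* is the following experiment. Given $x$, draw a length $\tau\in\{1,\dots,N+1\}$, conditionally independent of $Y$, with
$$\mathbb P(\tau>n\mid x)=V_n(x)^{-p}\qquad(0\le n\le N).$$
Then reveal the word $Y_{[0,\tau)}$. If $x$ has law $\mu$, the word $w$ is revealed with probability $P_\mu(w)=\mu(h_{|w|}\kappa_w)$, where $h_{N+1}=V_N^{-p}$ and
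$$h_n=V_{n-1}^{-p}-V_n^{-p}=p\,a_n\int_0^1(V_{n-1}+ta_n)^{-p-1}dt\qquad(1\le n\le N).$$
These formulas show that, for $|w|=n$ and with $C$ independent of $N$,
$$\Big|\log\frac{h_n(z)}{h_n(z')}\Big|+\Big|\log\frac{\kappa_w(z)}{\kappa_w(z')}\Big|\le C\sum_{j<n}d(f^jz,f^jz')^\alpha.\tag{5.1}$$
By Proposition 4.3, there is $c_1>0$ such that for large $N$
$$\mathbb E_m\tau=\sum_{n\le N}m(V_n^{-p})\ge c_1\Lambda_N.\tag{5.2}$$

**Lemma 5.1.** *Given $R$ and $\varepsilon>0$, there are $\varepsilon_1>0$ and a finite partition $\mathcal Q$ into sets of positive measure with the following property. If $\mu$ is $R$-regular and $|\mu(Q)-m(Q)|\le\varepsilon_1m(Q)$ for all $Q\in\mathcal Q$, then for every $N$*
$$\sum_w|w|\,|P_\mu(w)-P_m(w)|\le\varepsilon\Lambda_N.$$

*Proof.* By Lemma 4.2 and (2.1), $\sum_{n\le N}\mu\{V_n\le K\}\le CK^{p-1}\Lambda_N$ for every $R$-regular $\mu$. Since $V_n\le(1+\Gamma)V_{n-1}$, we also have
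$$\mathbb P(\tau>n,\ V_\tau>K\mid x)\le C\max\{V_n(x),K\}^{-p}.$$
Summing over $n$ and over dyadic ranges of $V_n$ gives
$$\mathbb E_\mu\tau\le C\Lambda_N,\qquad\mathbb E_\mu[\tau\,1_{\{V_\tau>K\}}]\le C\Lambda_N/K.\tag{5.3}$$

Given $K$ and $\varepsilon_1$, choose $r$ with $r^\alpha K$ much smaller than $\varepsilon_1$. Choose $\mathcal Q$ of diameter at most $\varepsilon_1r$. For a word $w$ of length $n$, let $H=h_n\kappa_w$ and $G=\{V_n\le K\}$. By (5.1), Lemma 2.2 and (2.2),
$$\sup_QA_r(H1_G)\le(1+C\varepsilon_1)\inf_QA_{r'}H\qquad(Q\in\mathcal Q).$$
With (2.1), this gives $\mu(H1_G)\le(1+C\varepsilon_1)m(H)$, and the same with $\mu$ and $m$ exchanged. Hence
$$|\mu(H)-m(H)|\le C\varepsilon_1(\mu+m)(H)+(\mu+m)(H1_{G^c}).$$
Multiply by $|w|$ and sum. By (5.3) the result is at most $C(\varepsilon_1+1/K)\Lambda_N$. ∎

**The coupling.** Take two copies of $(x,Y)$. In the first reveal $Y_{[-\ell,0)}$, and in the second reveal nothing. We now perform attempts in both copies, on successive disjoint time intervals.

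The time of each attempt is determined by what has been revealed so far. Its two outcomes are drawn from a coupling of their conditional laws. At the end, each copy is drawn from its conditional law given its own outcomes. By the tower property, this couples the two laws in (VWB).

The *state* of a copy at the current time $t$ is the conditional law of $f^tx$. Its density is proportional to a product of factors $\kappa_w\circ f^{j-t}$ and $h_n\circ f^{j-t}$, coming from disjoint time intervals before $t$. By (5.1) and (F1), all states are $R$-regular, with $R$ independent of $N$, of $\ell$ and of the schedule.

Fix $\varepsilon<c_1/2$, and take $\mathcal Q,\varepsilon_1$ from Lemma 5.1. Given $T$, call a state $\mu$ *ready* if $f^T_*\mu$ satisfies the hypothesis of that lemma. By Lemma 2.1 applied to the functions $1_Q$, we can choose $T$ so that the following holds: whenever $\sum\pi_i\mu_i\le m$ with $\mu_i$ $R$-regular, the $\mu_i$ that are not ready have total weight at most $\varepsilon$. Then choose $N$ so that (5.2) holds and $T\le\varepsilon\Lambda_N$.

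Starting at $t=0$, use this schedule.

- If either state is not ready, *idle*: increase $t$ by one and reveal nothing.
- Otherwise run a *cycle*. Skip $T$ steps, and perform an attempt in both copies with maximally coupled outcomes $w,w'$. Then move to time $t+T+\max\{|w|,|w'|\}$.

For fixed $t$, the histories in which $t$ is a decision time are disjoint events. Their probabilities and states therefore satisfy $\sum\pi_i\mu_i\le m$ in each copy. So we idle at time $t$ with probability at most $2\varepsilon$.

Given the past, a cycle has expected length at least $c_1\Lambda_N/2$, by (5.2) and Lemma 5.1. Let $\mu,\mu'$ be the two states after the skip. The expected number of disagreements in the cycle is at most
$$T+\mathbb E\big[(|w|+|w'|)1_{w\ne w'}\big]=T+\sum_w|w|\,|P_\mu(w)-P_{\mu'}(w)|\le3\varepsilon\Lambda_N.$$
Summing over the cycles that start before time $n$, the expected number of disagreements in $[0,n)$ is at most
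$$2\varepsilon n+(6\varepsilon/c_1)(n+T+N+1).$$
Taking $n=T+N+1$ proves (VWB). ∎

## 6. The coboundary case: geometry

**In §§6–7 we assume that $\varphi$ is a coboundary.**

We may assume that $E^c$ has an $f$-invariant orientation, because factors and roots of Bernoulli systems are Bernoulli [Or]. Passing to a connected double cover preserves accessibility. Indeed, there are at most two accessibility classes upstairs, permuted transitively by the deck group. They are $\sigma$-compact, so they have interior by Baire's theorem. They are therefore open, and there is only one.

### 6.1. The center flow

Now $E^c$ is spanned by a $Df$-invariant Hölder vector field $\partial_c$. Let $\eta$ be the 1-form with $\eta(\partial_c)=1$ and kernel $E^s\oplus E^u$. Decrease $\alpha$ so that $\eta$ is $\alpha$-Hölder.

Center arcs keep their length, up to a bounded factor, under all iterates. So if two forward orbits stay close, the unstable arc in (F2) is trivial. If the backward orbits also stay close, the stable arc is trivial too. Applying this to two integral curves from one point shows that $\partial_c$ is uniquely integrable. It generates a continuous flow $\Phi_t$ commuting with $f$.

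If two forward orbits are asymptotic, the center arc in (F2) is also trivial. Hence $\Phi_t$ preserves $W^s$, and likewise $W^u$. Points at distance $\delta$ on a stable or unstable leaf stay close for $c\log(1/\delta)$ iterates in both time directions, and so do their images under $\Phi_t$. Thus $\Phi_t$ is uniformly Hölder for $|t|\le r_0$.

By (F2), the sets $W^{cs}_{loc}(x)=\bigcup_{|t|<r_0}\Phi_tW^s_{loc}(x)$ are $C^1$ discs, as are the analogous sets $W^{cu}_{loc}(x)$.

Given $x_0$, let $U^u,U^s$ be the closed unstable and stable discs of radius $\varepsilon_0\ll r_0$ at $x_0$. For $\xi\in U^u$ and $\zeta\in U^s$, let $[\xi,\zeta]=W^{cs}_{loc}(\xi)\cap W^u_{loc}(\zeta)$. Define the *temporal distance* $\Delta(\xi,\zeta)$ by
$$\Phi_{\Delta(\xi,\zeta)}[\xi,\zeta]\in W^s_{loc}(\xi).$$
It is continuous, and it vanishes when $\xi=x_0$ or $\zeta=x_0$. It is the integral of $\eta$ over a loop of length $O(\varepsilon_0)$, so $|\Delta|\le C\varepsilon_0^{1+\alpha}\le\varepsilon_0/100$. The map $(\xi,\zeta,t)\mapsto\Phi_t[\xi,\zeta]$ gives topological coordinates near $x_0$.

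Suppose that $\Delta$ vanished identically near $(x_0,x_0)$ for every $x_0$. Then the sets $\{t=\mathrm{const}\}$ would be the plaques of a codimension-one topological foliation whose leaves are unions of stable leaves and of unstable leaves. This contradicts accessibility. So we **fix $x_0$ such that $\Delta\not\equiv0$ for every $\varepsilon_0$**.

### 6.2. Comparison with a product measure

Let $m'$ be the measure $d\xi\,d\zeta\,dt$ on $U^u\times U^s\times[-\varepsilon_0,\varepsilon_0]$, transported to $M$ by these coordinates. Let $O$ be the interior of the part where $|t|\le\varepsilon_0/2$, and let $O'\Subset O$ be a nonempty open set. Write $X^{(r)}$ for the $r$-neighborhood of $X$.

**Lemma 6.1.** *Given $\sigma>0$, the following hold if $\varepsilon_0$ is small enough, for all small $r$.*

*(a) Let $\psi$ be a holonomy along $W^{cs}$ between unstable discs at distance $O(\varepsilon_0)$. With volumes and neighborhoods taken in the leaves,*
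$$|\psi X|\le Cr^{-\sigma}|X^{(r)}|\quad\text{and}\quad|X|\le Cr^{-\sigma}|\psi(X^{(r)})|.$$
*The same holds with stable and unstable exchanged.*

*(b) We have $m'(X)\le Cr^{-\sigma}m(X^{(r)})$. For $X\subset O'$ we have $m(X)\le Cr^{-\sigma}m'(X^{(r)})$.*

*Proof.* (a) Let $n$ be minimal with $\lambda^n\le r$. Let $B_n(z,\rho)$ be the $f^n$-preimage of the leaf ball of radius $\rho$ at $f^nz$. Its volume is $\asymp\rho^u/J^u_n(z)$.

The forward orbits of $z$ and $\psi z$ stay $O(\varepsilon_0)$-close. Hence $J^u_n(z)/J^u_n(\psi z)=\exp O(n\varepsilon_0^\alpha)$. Moreover, if $\rho$ is a large fixed multiple of $\varepsilon_0$, then
$$\psi B_n(z,\rho)\subset B_n(\psi z,2\rho),\qquad\psi B_n(z,\rho/2)\supset B_n(\psi z,\rho/4).$$
Choose a maximal $\rho$-separated set $\{f^nz_i\}$ in $f^nX$, for the leaf metric. The sets $B_n(z_i,\rho)$ cover $X$. The sets $B_n(z_i,\rho/2)$ are disjoint and contained in $X^{(r)}$. Summing volumes proves both inequalities.

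(b) Apply (a) with a smaller exponent $\sigma'$. Let $g_r(y)$ be the leaf volume of $X^{(r)}\cap W^u_{loc}(y)$. For fixed $(\zeta,t)$, the map $\xi\mapsto\Phi_t[\xi,\zeta]$ is a holonomy into $W^u_{loc}(\Phi_t\zeta)$. So
$$m'(X)\le Cr^{-\sigma'}\iint g_r(\Phi_t\zeta)\,d\zeta\,dt.$$
By (F1), $g_r(y)\le Cg_{2r}(y')$ when $d(y,y')\le cr^{1/\alpha}$. For fixed $t$, the map $\zeta\mapsto\Phi_t\zeta$ is a holonomy along $W^{cu}$. Applying (a) to the superlevel sets of $g_r$ gives
$$m'(X)\le Cr^{-\sigma'(1+1/\alpha)}\int\!\!\int_{W^s_{loc}(\Phi_tx_0)}g_{2r}(y)\,dy\,dt.$$
On $W^{cs}_{loc}(x_0)$ the coordinate $t$ is $C^1$, with differential $\eta$. By the coarea formula and the absolute continuity of $W^u$, the last double integral is at most $Cm(X^{(2r)})$. Taking the same steps in reverse order proves the other inequality. ∎

Once $\varepsilon_0$ is fixed, constants may depend on it.

### 6.3. Quantitative non-integrability

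Put $b=1/(1+\alpha)$. It is essential that $b<1$. The next proof counts vortices, as in Ginzburg–Landau theory.

**Proposition 6.2.** *If $\varepsilon_0$ is small enough, there are $c,k_0>0$ such that for all $|k|\ge k_0$ and all measurable $\chi_1,\chi_2$ of modulus one,*
$$\int_{U^u\times U^s}\big|e^{ik\Delta(\xi,\zeta)}-\chi_1(\xi)\chi_2(\zeta)\big|^2d\xi\,d\zeta\ge c|k|^{-b}.$$

*Proof.* Work in a smooth chart. Let $\Sigma$ be the hyperplane through $x_0$ tangent to $E^s\oplus E^u$. Identify $(\xi,\zeta)$ with the point $z$ where the local flow line of $[\xi,\zeta]$ meets $\Sigma$, and write $z=(\xi_z,\zeta_z)$.

Define $\tau^s,\tau^u$ by $\Phi_{\tau^s(z)}z\in W^s_{loc}(\xi_z)$ and $\Phi_{\tau^u(z)}z\in W^u_{loc}(\zeta_z)$. Then $\Delta=\tau^s-\tau^u$.

If $\xi_z=\xi_{z'}$, then $z$ is joined to $z'$ by a stable arc and a flow arc of duration $\tau^s(z)-\tau^s(z')$, both of length $O(|z-z'|)$. Integrating $\eta$ along this path gives
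$$\tau^s(z')-\tau^s(z)+\eta_z(z'-z)=O(|z-z'|^{1+\alpha}).\tag{6.1}$$
The same holds for $\tau^u$ when $\zeta_z=\zeta_{z'}$.

*Step 1: a square with nonzero circulation.* Suppose $\eta|_\Sigma=d\vartheta$ near $x_0$. By (6.1), $\tau^s+\vartheta$ would depend only on $\xi$, and $\tau^u+\vartheta$ only on $\zeta$. Since $\Delta$ vanishes on the axes, it would vanish near $x_0$, contrary to our choice.

So some small coordinate square has nonzero circulation. By continuity, there is a box in $\Sigma$, compactly inside the coordinate domain, that is the product of a square and a $(D-3)$-cube and such that every square slice $\Pi$ has $|\oint_{\partial\Pi}\eta|\ge c$.

Fix a small $\varepsilon>0$. For large $|k|$, choose $r$ dividing the side of the square, with $\varepsilon/4\le|k|r^{1+\alpha}\le\varepsilon$. Place a lattice of mesh $r$ in the box. It has at least $cr^{-(D-3)}$ square slices.

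*Step 2: phases at good vertices.* Put $g^s=e^{ik\tau^s}\overline{\chi_1(\xi)}$ and $g^u=e^{ik\tau^u}\chi_2(\zeta)$. The integrand in the proposition is $|g^s-g^u|^2$. For a vertex $z$, let
$$U^u_z=\{\xi:|(\xi,\zeta_z)-z|<r\},\qquad U^s_z=\{\zeta:|(\xi_z,\zeta)-z|<r\}.$$
Let $z'$ be equal or adjacent to $z$. By local product structure, $U^u_{z'}\times U^s_z\subset B(z,C_1r)$ for a constant $C_1$. By Lemma 6.1(a) with $\sigma=\alpha/2$, this rectangle has $d\xi\,d\zeta$-measure at least $cr^{D-1+\alpha}$.

Call $z$ *good* if
$$\int_{B(z,C_1r)}|g^s-g^u|^2d\xi\,d\zeta\le\varepsilon^2r^{D-1+\alpha},$$
and *bad* otherwise.

For $*=s,u$, let $G^*_z(w)=g^*(w)e^{ik\eta_z(w-z)}$. By (6.1), up to $O(\varepsilon)$ on $B(z,C_1r)$, the function $G^s_z$ depends only on $\xi$ and $G^u_z$ only on $\zeta$. Let $\phi(z)$ be the mean of $G^u_z(\xi_z,\cdot)$ over $U^s_z$. If $z$ is good, averaging over $U^u_{z'}\times U^s_z$ gives
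$$\frac1{|U^u_{z'}|}\int_{U^u_{z'}}|G^s_z(\xi,\zeta_{z'})-\phi(z)|\,d\xi=O(\varepsilon).$$
In particular $|\phi(z)|=1+O(\varepsilon)$. If $z'$ is also good, compare this estimate for the pairs $(z,z')$ and $(z',z')$ to get
$$\phi(z)=\phi(z')\exp\Big(ik\int_z^{z'}\eta\Big)+O(\varepsilon).\tag{6.2}$$

*Step 3: counting bad vertices.* Set $\phi=1$ at bad vertices. For each oriented edge $(z,z')$, choose $\omega(z,z')=-\omega(z',z)\in[-\pi,\pi]$ congruent modulo $2\pi$ to
$$\arg\phi(z')-\arg\phi(z)+k\int_z^{z'}\eta.$$
For a lattice square $\square$, the number
$$n(\square)=\sum_{\partial\square}\omega-k\oint_{\partial\square}\eta$$
lies in $2\pi\mathbb Z$. Since $|k\oint_{\partial\square}\eta|\le C|k|r^{1+\alpha}\le C\varepsilon$, it is bounded. If all four vertices are good, (6.2) gives $n(\square)=O(\varepsilon)$, and so $n(\square)=0$.

Sum over the squares of one slice. The interior edges cancel, which leaves
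$$c|k|\le C/r+C\,\#\{\text{bad vertices of the slice}\}.$$
As $1/r=o(|k|)$, each slice has at least $c|k|$ bad vertices. The balls $B(z,C_1r)$ have bounded overlap, so
$$\int|g^s-g^u|^2\ge c|k|\,r^{-(D-3)}\,r^{D-1+\alpha}=c|k|r^{2+\alpha}\asymp|k|^{-b}.\qquad∎$$

## 7. The coboundary case: equidistribution

Fix $\gamma\in(b,1)$.

**Proposition 7.1.** *Let $0<h\le1$, with $\log h$ being $(2/\delta)$-Lipschitz and $m(h)\ge c\delta^D$. Let $T=\lfloor\delta^{-\gamma}\rfloor$. Then, uniformly in $h$ as $\delta\to0$,*
$$\|E_Th-m(h)\|_2=o(m(h)).$$

*Proof.* We argue along an arbitrary sequence of pairs $(\delta,h)$ with $\delta\to0$. Choose $\beta>0$ with $b(1+\beta)+3\beta<\gamma$. Let $L=\lceil C_0\log(1/\delta)\rceil$, with $C_0$ large. Call a quantity *negligible* if it is $O(\delta^{10D})$.

*Step 1: a function almost constant along unstable leaves.* The numbers $v_i=\|E_ih\|_2^2$ are nonincreasing and lie in $[c\delta^{2D},1]$. Apply the pigeonhole principle to their logarithms. There is $i\ge0$ with $i+3L\le T$ such that, writing $v=v_i$,
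$$v-v_{i+3L}\le C(L^2/T)\,v\le\delta^{\gamma-\beta}v.$$
Put
$$H=h\circ f^{i+L},\qquad F=(A_{r_0}H)\circ f^L,\qquad F^u=(E_{2L}H)\circ f^L=(E_{i+3L}h)\circ f^{i+2L}.$$

The operator $A_{r_0}$ integrates against a Hölder weight times the conditional measure of $m$. By §2.2, $A_{r_0}H-A_{r_0}E_{-L}H$ is therefore negligible. The same argument shows that $\|A_{2r_0}H\|_2^2\le Cv$.

Next, $\|E_{-L}H-E_{2L}H\|_2^2=v-v_{i+3L}$, and $A_{r_0}E_{2L}H=E_{2L}H$ off a set of negligible measure. Hence $\|F-F^u\|_2^2\le C\delta^{\gamma-\beta}v$. Since $F^u$ is $f^L\mathcal P$-measurable, the function
$$e(x)=\int_{W^u_{r_0}(x)}(r_0-d(x,x'))\,|F(x)-F(x')|^2dx'$$
satisfies
$$m(e)\le C\delta^{\gamma-\beta}v.\tag{7.1}$$

*Step 2: regularity in the other directions.* Suppose that $d(x,y)\le\delta'\le\delta$ and that $W^u_{2r_0}(x)$ lies within $\delta'$ of $W^u_{3r_0}(y)$. Lemma 2.2, with $n=i+L\le1/\delta$, gives
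$$|A_{r_0}H(x)-A_{r_0}H(y)|\le C\big(\delta'/\delta+\delta'^{\,\alpha}\big)A_{2r_0}H(x).\tag{7.2}$$
By (F1), the left side is thus always at most $C\delta^{-1}d(x,y)^{\alpha^2}$. For $C_0$ large, it follows that
$$F\text{ has negligible oscillation on every local stable leaf.}\tag{7.3}$$

Let $\delta_1=\delta^{1+\beta}$ and $F'=\delta_1^{-1}\int_0^{\delta_1}F\circ\Phi_t\,dt$. The flow commutes with $f$ and preserves $W^u$, so (7.2) applies with $\delta'=C\delta_1$. It gives
$$\|F'-F\|_2^2=o(v).\tag{7.4}$$

There is also a constant $C_2$, independent of $\varepsilon_0$, such that $F$, $F'$ and $e$ have negligible oscillation on balls of radius $\delta^{C_2}$. Now fix $\varepsilon_0$ so that Proposition 6.2 holds and Lemma 6.1 holds with $\sigma=\beta/C_2$. Applying Lemma 6.1(b) to the superlevel sets of $e$ gives
$$m'(e)\le C\mathcal E,\qquad\mathcal E:=\delta^{\gamma-2\beta}v.$$

*Step 3: reduction to a function of one variable.* Let $q(\zeta,t)=A_{r_0/2}F(\Phi_t\zeta)$. The point $x=\Phi_t[\xi,\zeta]$ lies on the unstable leaf of $\Phi_t\zeta$, at distance $O(\varepsilon_0)$ from it. So $|F(x)-q(\zeta,t)|^2\le Ce(x)$, and
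$$\iiint_{|t|\le\varepsilon_0}|F(\Phi_t[\xi,\zeta])-q(\zeta,t)|^2\,d\xi\,d\zeta\,dt\le C\mathcal E.\tag{7.5}$$
Replace $t$ by $t+\Delta(\xi,\zeta)$ and use (7.3):
$$\iiint_{|t|\le0.99\varepsilon_0}|F(\Phi_t\xi)-q(\zeta,t+\Delta(\xi,\zeta))|^2\,d\xi\,d\zeta\,dt\le C\mathcal E.$$
By Fubini, choose $\zeta_1$ for which the corresponding integral in $(\xi,t)$ is at most $C\mathcal E$. Put $q_1=q(\zeta_1,\cdot)$ and $\Delta_1(\xi,\zeta)=\Delta(\xi,\zeta)-\Delta(\xi,\zeta_1)$. Then
$$\iiint_{|t|\le0.9\varepsilon_0}|q(\zeta,t)-q_1(t-\Delta_1(\xi,\zeta))|^2\,d\xi\,d\zeta\,dt\le C\mathcal E.\tag{7.6}$$
Let $\Omega=\Delta_1(\xi,\zeta)-\Delta_1(\xi',\zeta)$, so that $|\Omega|\le\varepsilon_0/25$. Comparing (7.6) for $\xi$ and $\xi'$ gives
$$\int\!\!\int_{|t|\le0.8\varepsilon_0}|q_1(t+\Omega)-q_1(t)|^2\,dt\,d\xi\,d\xi'\,d\zeta\le C\mathcal E.\tag{7.7}$$

*Step 4: Fourier analysis along the center.* The use of the temporal distance to control center frequencies is in the spirit of Dolgopyat [Do].

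The function $\Omega$ is continuous on a connected domain and takes the value $0$. It is not identically zero: otherwise, taking $\xi'=x_0$ and then $\zeta=x_0$ would give $\Delta\equiv0$. We deduce two facts, both uniform in $\zeta_1$.

First, by compactness and antisymmetry, $\Omega\ge c$ on a set of measure at least $c$. Second,
$$\int|e^{ik\Omega}-1|^2\,d\xi\,d\xi'\,d\zeta\ge c|k|^{-b}\qquad(|k|\ge1).\tag{7.8}$$
For $|k|\ge k_0$, this is Proposition 6.2 applied for each fixed $\xi'$. For $1\le|k|\le k_0$, it follows by compactness.

By the first fact and (7.7), there is $\ell\in[c,\varepsilon_0/25]$ with $\int_{|t|\le0.8\varepsilon_0}|q_1(t+\ell)-q_1(t)|^2dt\le C\mathcal E$. Let $q_2$ be the $\ell$-periodic function equal to $q_1$ on $[0,\ell)$. Only boundedly many periods are involved, so $\int_{|t|\le0.7\varepsilon_0}|q_1-q_2|^2\le C\mathcal E$.

By (7.7), (7.8) and Parseval's identity,
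$$\sum_{k\in(2\pi/\ell)\mathbb Z\setminus\{0\}}|k|^{-b}|\hat q_2(k)|^2\le C\mathcal E.$$
Averaging over intervals of length $\delta_1$ multiplies $|\hat q_2(k)|^2$ by at most $\min\{1,4/(k\delta_1)^2\}\le2(|k|\delta_1)^{-b}$. So the averaged function is within squared $L^2$-distance $C\delta_1^{-b}\mathcal E$ of the constant $\bar q=\hat q_2(0)\in[0,1]$.

With (7.5) and (7.6), this gives $\int_O|F'-\bar q|^2dm'\le C\delta_1^{-b}\mathcal E$. By Lemma 6.1(b),
$$\int_{O'}|F'-\bar q|^2\,dm\le C\delta^{\gamma-3\beta-b(1+\beta)}v=o(v).$$

*Step 5: accessibility.* By (7.4), $(F-\bar q)/\sqrt v\to0$ in $L^2(O')$. Consider the set of points that have a neighborhood on which this convergence holds. By (7.1), (7.3) and absolute continuity, it is a union of unstable leaves and of stable leaves. It is nonempty, so it equals $M$.

Therefore $\|F^u-\bar q\|_2^2=o(v)$, and so $v_{i+3L}-m(h)^2=o(v)$. Since $v_{i+3L}=(1-o(1))v$, we get $v=(1+o(1))m(h)^2$. Finally,
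$$\|E_Th-m(h)\|_2^2\le v_{i+3L}-m(h)^2=o(m(h)^2).\qquad∎$$

### Proof of (VWB) when $\varphi$ is a coboundary

Let $T'=T+L$. For each value $j$ of the word $Y_{[-\ell,0)}$, let $\pi_j$ be its probability, and let $\mu_j$ be the conditional law of $f^{T'}x$. These measures, and the conditional laws of $x$, are $R$-regular with $R$ independent of $\ell$.

Consider the Markov kernel
$$\mathcal K(x,z)=e^{-d(x,z)/\delta}\Big/\int e^{-d(x,z')/\delta}\,dm(z').$$
Each function $c\delta^D\mathcal K(\cdot,z)$ satisfies the hypotheses of Proposition 7.1. Apply Lemma 2.1 and integrate over $z$:
$$\sum_j\pi_j\|\mu_j\mathcal K-m\mathcal K\|_{TV}=o(1).$$
The kernel moves a point by more than $\delta\log(1/\delta)$ with probability $o(1)$. So $\mu_j$ and $m$ have a coupling $(x,y)$ with $d(x,y)\le2\delta\log(1/\delta)$ outside an event of probability $\varepsilon_j$, where $\sum\pi_j\varepsilon_j=o(1)$.

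Let $r=\delta\log^2(1/\delta)$ and $n=\lfloor\delta^{-(1+\gamma)/2}\rfloor$. Then $nr\to0$ and $T'/n\to0$. The functions $\log\kappa_a$ are Lipschitz. So for close pairs $(x,y)$, Lemma 2.2 and (2.2) give
$$A_r\kappa_w(x)\le(1+o(1))A_{r'}\kappa_w(y),$$
uniformly over words $w$ of length $n$. Both families sum to $1$ over $w$, so they are $o(1)$-close in $\ell^1$. Integrating over the coupling and using (2.1),
$$\sum_j\pi_j\sum_{|w|=n}|\mu_j(\kappa_w)-m(\kappa_w)|=o(1),$$
uniformly in $\ell$.

Thus the conditional and unconditional laws of $Y_{[T',T'+n)}$ can be coupled to agree with probability $1-o(1)$. The first $T'$ symbols are a fraction $o(1)$ of the interval $[0,T'+n)$. This proves (VWB) and completes the proof of Theorem A. ∎
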